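\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bb}{\mathbb}
\newcommand{\calO}{\mathcal O}
\newcommand{\calD}{\mathcal D}
\newcommand{\calV}{\mathcal V}
\newcommand{\hec}{\mathcal H(G,K)}
\newcommand{\SKX}{\mathcal S(K\backslash X)}
\newcommand{\LKX}{L^2(K\backslash X)}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\vphi}{\varphi}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Spherical functions on $p$-adic affine homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an affine homogeneous space of an unramified reductive $p$-adic group, and let $K$ be a hyperspecial subgroup. We prove an explicit Plancherel formula for the $K$-invariant functions on $X$. The space need not be spherical or have good reduction, and the residual characteristic is arbitrary. The formula is a single integral over a compact torus, and its constant involves the order of the little Weyl group of $X$. For spherical $X$ we also give, at every prime, the Cartan decomposition, the volumes of the $K$-orbits, and a formula of Macdonald type valid at every point.
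\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $k$ be a finite extension of $\bb Q_p$, with ring of integers $\calO$, prime element $\pi$ and residue field $\bb F_q$. Let $\bb G$ be a connected reductive group scheme over $\calO$, and let $\bb X$ be an affine homogeneous $\bb G$-variety over $k$ with a rational point. Thus $\bb X=\bb G/\bb H$, where $\bb H$ is any reductive $k$-subgroup, possibly disconnected. Ordinary letters denote sets of $k$-points, and $K=\bb G(\calO)$. The basic problems of harmonic analysis on $K\backslash X$ are to classify the $K$-orbits, to compute the \emph{spherical functions} (the $K$-invariant eigenfunctions of the Hecke algebra $\hec$), and to expand functions in terms of them.

Macdonald \cite{Mac} solved these problems for groups. Hironaka and Komori \cite{HK} solved them for unitary hermitian matrices with $p$ odd, and Hironaka \cite{Hi2} treated $p=2$, assuming $v_\pi(2)\le1$ for odd size. Further classical spaces are studied in \cite{CZ} and \cite{On}. There are also general results, each with a restriction. Hironaka's formula \cite[\S2]{Hi1} applies to points whose Iwahori orbit lies in the open Borel orbit, and it has to be checked for each space that these points meet every $K$-orbit. Sakellaridis \cite{Sa} obtains the Plancherel formula for spherical varieties of split groups, under axioms of good reduction and further hypotheses, such as the uniqueness of the open $B$-orbit. The decompositions of $L^2(X)$ in \cite{SV} and \cite{Del} concern spherical or symmetric spaces, and leave the discrete series undetermined.

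The main result of this paper, Theorem 3, is the Plancherel formula for every $X$. To state our results, fix a Borel subgroup $\bb B=\bb T\bb N$ over $\calO$, and put $T_0=T\cap K$. Let $W$ be the relative Weyl group and $\Lambda\cong T/T_0$ the lattice of $k$-rational cocharacters of $\bb T$. A \emph{relative invariant of weight $\mu$} is a nonzero $f\in\ol k[\bb X]$ with $f(bx)=\mu(b)^{-1}f(x)$ for $b\in\bb B$. Let $\bb P=\bb L\bb U\supset\bb B$ be the common stabilizer of the lines spanned by relative invariants. Write $2\rho_P$ and $2\rho_L$ for the sums of the positive roots in $\bb U$ and $\bb L$, and $\delta_P$ and $\delta_L$ for their absolute values on $T$.

There is a relative invariant $d$ of weight $2m\rho_P$ for some $m\ge1$ (Lemma \ref{lem:d}), and
$$X^{op}=\{x\in X\mid d(x)\ne0\}\cong U\times\Sigma$$
for a slice $\Sigma$ on which $\bb L$ acts through a torus. Let $\Lambda_X$ be the image of $\Lambda$ in the cocharacter lattice of this torus. We decompose the invariant measure as $dx=du\,dy$, with $\vol(U\cap K)=1$.

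Call $x$ \emph{reduced} if $|d(gx)|\le|d(x)|$ for all $g\in\bb G(\ol\calO)$, where $\ol\calO$ is the ring of integers of $\ol k$. Let $S(x)$ be the image in $T_0\backslash\Sigma$ of the set of reduced points of $Kx$. If $\bb X$ is spherical, that is, if $\bb B$ has an open orbit, then $\Sigma$ consists of finitely many orbits $Ty_j$. In \S1 we define a finite set $\Delta$ of sums of positive roots, which cuts out the valuation cone of $\bb X$, and prove the following.

\bigskip\noindent
{\bf Theorem 1.} {\it Assume that $\bb X$ is spherical.

{\rm(1)} Each $S(x)$ is finite and nonempty, and $Kx=Kx'$ if and only if $S(x)\cap S(x')\neq\emptyset$.

{\rm(2)} There is a constant $a$ with the following properties. If $\pair\gamma\lam\ge a$ for all $\gamma\in\Delta$, then $S(\pi^\lam y_j)=\{T_0\pi^\lam y_j\}$. If $\pair\gamma\lam\le-a$ for some $\gamma\in\Delta$, then $T_0\pi^\lam y_j$ belongs to no $S(x)$.

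{\rm(3)} One has $\vol(Kx)=p(x)^{-1}\sum_{y\in S(x)}\vol(T_0y)$, where $p(x)$ is the proportion of elements of $\bb G(\bb F_q)$ whose lifts $\kappa\in K$ make $\kappa x$ reduced.}

\bigskip
Set $Z=\mathrm{Hom}(\Lambda_X,\bb C^\times)$, and write $z\sim z'$ if $z\delta_L^{-1/2}$ and $z'\delta_L^{-1/2}$ are $W$-conjugate. Define $t(g)\in\pi^\Lambda$ by $g\in Kt(g)N^-$, where $N^-$ is opposite to $N$, and put
\begin{equation}\label{eq:c}
c(z)=\int_U(z^{-1}\delta_P^{1/2})(t(u))\,du,\qquad Q=q^{-\dim\bb U}\,\sharp(\bb G/\bb P)(\bb F_q).
\end{equation}
By the Gindikin--Karpelevich formula \cite{Cas}, $c(z)$ continues to a rational function, which is a product over the roots in $U$. For split $G$ it is
$$c(z)=\prod_{\alpha\text{ in }\bb U}\frac{1-q^{-1}\chi(\alpha^\vee)^{-1}}{1-\chi(\alpha^\vee)^{-1}},\qquad\chi=z\delta_L^{1/2}.$$

For spherical $\bb X$, put $e_j(uty_j;z)=(z\delta_P^{1/2})(t)$ for $u\in U$, $t\in T$, and extend $e_j$ by zero to $X$. The Poisson integrals $\omega_j(x;z)=\int_Ke_j(\kappa x;z)\,d\kappa$ continue to rational functions of $z$. Let $\mathbf e$ and $\boldsymbol\omega$ be the column vectors $(e_j)$ and $(\omega_j)$. The next theorem is proved in \S3.

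\bigskip\noindent
{\bf Theorem 2.} {\it Assume that $\bb X$ is spherical. For generic $z$ and every $x\in X$,
$$\boldsymbol\omega(x;z)=\frac1Q\sum_{z'\sim z}c(z')\,\Gamma(z,z')\,\frac1{\sharp S(x)}\sum_{y\in S(x)}\mathbf e(y;z').$$
The matrices $\Gamma(z,z')$ do not depend on $x$, and $\Gamma(z,z)=1$. Whenever a functional equation $\boldsymbol\omega(\ ;z)=M\boldsymbol\omega(\ ;z')$ holds, one has $\Gamma(z,z')=M$.}

\bigskip
Now let $\bb X$ be arbitrary. The lattice $\Lambda_X$ has a $T_0$-stable fundamental domain $\mathcal F$ in an open subset of $\Sigma$ of full measure. On the space $\SKX$ of compactly supported $K$-invariant functions we define the spherical Fourier transform
\begin{equation}\label{eq:F}
F\vphi(z;y)=\sum_{\lam\in\Lambda_X}z(\lam)\,\delta_P(\pi^\lam)^{-1/2}\int_U\vphi(u\pi^\lam y)\,du\qquad(y\in\mathcal F),
\end{equation}
continued rationally in $z$. It has the form $\int_X\vphi(x)\omega(x;z,y)\,dx$ for a spherical function $\omega(\ ;z,y)$. In the spherical case $\mathcal F=\bigsqcup_jT_0y_j$ and $\omega_j(x;z)=\vol(T_0y_j)\,\omega(x;z,y_j)$. Let $Z^1\subset Z$ be the torus of unitary characters, with Haar measure $dz$ of volume $1$. Let $W_X$ be the group of Galois-fixed elements in Knop's little Weyl group of $\bb X$.

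\bigskip\noindent
{\bf Theorem 3.} {\it Let $X$ be any affine homogeneous space as above.

{\rm(1) (Plancherel formula)} For $\vphi,\psi\in\SKX$,
$$\int_X\vphi(x)\ol{\psi(x)}\,dx=\frac Q{\sharp W_X}\int_{Z^1}\int_{\mathcal F}F\vphi(z;y)\,\ol{F\psi(z;y)}\,dy\,\frac{dz}{|c(z)|^2}.$$

{\rm(2) (Inversion formula)} For $\vphi\in\SKX$ and $x\in X$,
$$\vphi(x)=\frac Q{\sharp W_X}\int_{Z^1}\int_{\mathcal F}F\vphi(z;y)\,\ol{\omega(x;z,y)}\,dy\,\frac{dz}{|c(z)|^2}.$$

{\rm(3)} The spectral measure of $\hec$ on $\LKX$ is equivalent to the image of $dz$ under $z\mapsto W(z\delta_L^{-1/2})$. In particular, if $\bb P\ne\bb G$, no spherical function on $X$ is square integrable.}

\bigskip
Besides all symmetric spaces, this covers non-spherical spaces such as regular semisimple conjugacy classes. Part (3) agrees with the predictions of Clozel \cite{Cl} and Sakellaridis--Venkatesh \cite{SV}.

In a general space a $K$-orbit is not known to contain a reduced point. We show instead that the orbits which do contain one generate $\SKX$ over $\hec$, in a uniform way (\S2). We then move a function to infinity by a unitary function of the Hecke operators, and find that exactly the directions in the valuation cone carry its norm (\S4). The solid angle of this cone gives the factor $1/\sharp W_X$.

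Several ideas are borrowed. Iwahori-fixed lifts from the Jacquet module go back to Casselman \cite{Cas}. Our map $\vphi\mapsto\vphi^\infty$ is the unramified asymptotics map, whose support and relation to the horospherical transform are treated for groups in \cite{BK} and for spherical varieties in \cite{SV}. The use of the tiling by valuation cones also comes from \cite{SV}. Reduced points imitate the generic translates of formal curves in Luna--Vust theory. Lemma \ref{lem:unique} is an integral analogue of Knop's local structure theorem in positive characteristic, and the existence of reduced points is close to the theorem of Knop and R\"ohrle \cite{KR} that sphericity survives specialization.

We do not evaluate the matrices $\Gamma(z,z')$ in general. Under the hypotheses of \cite[\S3]{Hi1} they reduce to gamma factors of small prehomogeneous vector spaces. Appendices A and B contain two auxiliary results, and Appendix C compares our formulas with \cite{HK}.

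Throughout, roots and weights are taken over $\ol k$ unless called relative. We fix an inner product on the cocharacters of $\bb T$, invariant under the absolute Weyl group and the Galois group. For a subgroup $Y\subset G$ we write $Y_0=Y\cap K$, and for compact $Y$ we write $e_Y$ for averaging over $Y$. The Iwahori subgroup is $I=B_0N_1^-$, where $N_1^-$ is the kernel of reduction in $N_0^-$. We call $\lam$, or $\pi^\lam$, \emph{deep} if $\pair\alpha\lam$ is large enough for all simple roots $\alpha$. Characteristic functions are denoted by $\ch$.

\section{The space $X$ and its $K$-orbit decomposition}

{\bf 1.1.} Since $\bb H$ is reductive, the square of the canonical bundle of $\bb X$ has a nonzero invariant section $\varpi$. We take $dx=|\varpi|^{1/2}$. The following lemma is proved in Appendix A.

\begin{lem}\label{lem:d}
There is a relative invariant $d\in k[\bb X]$ of weight $\mu=2m\rho_P$ for some $m\ge1$. If $\bb X$ is spherical, it can be chosen so that $\bb X^{op}=\{d\ne0\}$ is the open $\bb B$-orbit.
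\end{lem}

Fix such a $d$, and let $\Sigma\subset\bb X^{op}$ be the subvariety where $\eta d=0$ for all $\eta\in\mathrm{Lie}\,\bb U^-$. We use the same letter for its set of $k$-points. The local structure theorem \cite[\S2]{Kn} states:
\begin{itemize}
\item The action map $\bb U\times\Sigma\to\bb X^{op}$ is an isomorphism. We write $\pr$ for the projection to $\Sigma$.
\item The slice $\Sigma$ is $\bb L$-stable, and $[\bb L,\bb L]$ acts trivially on it.
\item The $\bb U$-component of $x$ is a polynomial function of the quotients $(\eta d)(x)/d(x)$, $\eta\in\mathrm{Lie}\,\bb G$.
\end{itemize}
Hence $\ol k[\Sigma]$ is generated by $d^{-1}$ and finitely many relative invariants $d_0=d,d_1,\dots,d_r$. Their weights $\mu_i$ extend to $\bb L$, and $\Lambda_X$ is the quotient of $\Lambda$ by their common kernel. The domain $\mathcal F\subset\{d_0\cdots d_r\ne0\}$ is obtained by fixing representatives for the $\Lambda_X$-orbits of the vectors $(|d_i(y)|)_i$.

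Let $V_i$ be the irreducible module generated by $d_i$, and let $\ell_i(x)\in V_i^*$ be evaluation at $x$. We give $V_i^*$ the Gauss norm
$$\|\ell\|=\max_{g\in\bb G(\ol\calO)}|(g\ell)(d_i)|,$$
which is the maximum of the norms of the weight components. Let $\ell_i^-$ be the lowest weight vector with $\ell_i^-(d_i)=1$, and let $\ell_{i,\gamma}(y)$ be the component of $\ell_i(y)$ of weight $\gamma-\mu_i$. Define $\Delta$ to be the set of $\gamma\ne0$ for which some $\ell_{i,\gamma}$ is not identically zero on $\Sigma$. For $y\in\Sigma$, $t\in\bb T$ and $u\in\bb U^-$ we have
\begin{align}
\mu_i(t)\,\ell_i(ty)&=d_i(y)\ell_i^-+\sum_{\gamma\in\Delta}\gamma(t)\,\ell_{i,\gamma}(y),\label{eq:exp1}\\
d_i(t^{-1}uty)&=d_i(y)+\sum_{\gamma\in\Delta}\gamma(t)\,(u\ell_{i,\gamma}(y))(d_i).\label{eq:exp2}
\end{align}

We drop the index $i=0$. A nonzero $\ell\in V^*$ is called reduced if $|\ell(d)|=\|\ell\|$, so that $x$ is reduced exactly when $\ell(x)$ is. For $g\in\bb G(\ol\calO)$, the vector $g\ell$ is reduced if and only if the reduction of $g$ lies in a certain nonempty, open, left $\bb P$-stable set $\Omega(\ell)\subset\bb G(\ol{\bb F}_q)$. If $\|\ell-\ell^-\|<1$, then $\Omega(\ell)$ is the big cell $\bb P\bb U^-$. The set $X^{red}$ of reduced points of $X$ is $I$-stable. By the third property above,
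\begin{equation}\label{eq:bdd}
\text{the $U$-components of the points of $X^{red}$ lie in a compact set.}
\end{equation}

\begin{lem}\label{lem:unique}
Let $u\in\bb U(\ol k)$. If $\ell$ and $u\ell$ are both reduced, then $u\in\bb U(\ol\calO)$.
\end{lem}

\begin{proof}
We may assume $\ell(d)=(u\ell)(d)=1$. Take a central cocharacter $\zeta$ of $\bb L$ which is positive on the roots in $\bb U$. If $u$ is not integral, there is $a\in\ol k$ with $|a|<1$ such that $u'=\zeta(a)u\zeta(a)^{-1}$ is integral and has nontrivial reduction. The operator $D=a^{\pair\mu\zeta}\zeta(a)$ fixes $\ell^-$ and multiplies the other weight spaces by positive powers of $a$. So $D\ell$ and $u'D\ell=Du\ell$ are both at distance less than $1$ from $\ell^-$. Hence right translation by the reduction of $u'$ preserves the big cell. This reduction therefore lies in $\bb P^-\cap\bb U=1$, a contradiction.
\end{proof}

\noindent{\bf 1.2.} Put $\calV=\{\xi\in\Lambda\otimes\bb R\mid\pair\gamma\xi\ge0\text{ for all }\gamma\in\Delta\}$. This cone contains the dominant chamber.

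\begin{lem}\label{lem:inside}
Let $C\subset\Sigma$ be compact, open and $T_0$-stable. Let $t=\pi^\lam$, with $\pair\gamma\lam$ large enough for all $\gamma\in\Delta$. Then $Y=U_0tC$ is the set of all reduced points of $KY$, and $e_K\ch_Y=Q^{-1}\ch_{KY}$.
\end{lem}

\begin{proof}
Let $y\in C$. By \eqref{eq:exp1}, $\Omega(\ell(ty))$ is the big cell. So, for $\kappa\in K$, the point $\kappa ty$ is reduced exactly when $\kappa\in P_0U_0^-$, and this set has volume $Q^{-1}$. By \eqref{eq:exp2}, $\pr(uty)\in tC$ for all $u\in U_0^-$. Lemma \ref{lem:unique} then gives $uty\in Y$. Finally $P_0$ preserves $Y$, because $L_0$ is generated by $T_0$ and unipotent elements.
\end{proof}

\begin{prop}\label{prop:angle}
The cone $\calV$ occupies the fraction $1/\sharp W_X$ of the unit sphere of $\Lambda\otimes\bb R$.
\end{prop}

\begin{proof}
For a cocharacter $\xi$ of $\bb T$ over $\ol k$, consider the condition that $\ol k(\bb X)$ has a $\bb G$-invariant valuation $v$ with $v(f)=-\pair\nu\xi$ for every relative invariant $f$ of weight $\nu$. These are the central valuations. By Knop \cite[Theorem 7.4]{Kn}, the cone spanned by such $\xi$ is a chamber for the little Weyl group, which acts as a finite orthogonal reflection group. We claim that the condition holds if and only if $\pair\gamma\xi\ge0$ for all $\gamma\in\Delta$.

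Assume these inequalities. Let $v(f)$ be the order in $s$ of $f(g\xi(s)y)\in\ol k[\bb G\times\Sigma][s^{\pm1}]$. This is an invariant valuation. By \eqref{eq:exp2}, a relative invariant of weight $\nu$ satisfies
$$f(pu\xi(s)y)=\nu(p)^{-1}s^{-\pair\nu\xi}\bigl(f(y)+O(s)\bigr)\qquad(p\in\bb P,\ u\in\bb U^-),$$
so $v$ is as required.

Conversely, let $v$ be given and let $\gamma\in\Delta$. Some $V_i$ contains a vector $f$ of weight $\mu_i-\gamma$ which is nonzero on $\Sigma$. Then $f\circ\pr$ is a rational $\bb B$-eigenfunction of that weight. It is a linear combination of elements of $V_i$ whose coefficients are polynomials in the $(\eta d)/d$. Since $v\ge v(d_i)$ on $V_i$ and $v\ge v(d)$ on $V$, we get $v(f\circ\pr)\ge v(d_i)$. This means $\pair\gamma\xi\ge0$, and the claim follows.

The Galois group preserves this chamber, and its fixed space $\Lambda\otimes\bb R$ meets the interior. A regular fixed vector lies in a unique translate of the chamber, and the translating element must be Galois-fixed. So the $W_X$-translates of $\calV$ tile $\Lambda\otimes\bb R$.
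\end{proof}

\noindent{\bf 1.3.} {\it Proof of Theorem 1.} Each $d_i$ is a unit on the open orbit, so it divides a power of $d$. The Gauss norm on $\ol k[\bb G]$ is multiplicative. Therefore
\begin{equation}\label{eq:all}
|d_i(x)|=\|\ell_i(x)\|\quad\text{for all $i$, if $x\in\bb X(\ol k)$ is reduced.}
\end{equation}

Fix $x\in X$, with stabilizer $\bb H_x$, and put $\Omega=\Omega(\ell(x))$. Let $g,g'\in\bb G(\ol\calO)$ reduce into $\Omega$. Then $g'x=utgx$ for some $u\in\bb U(\ol k)$ and $t\in\bb T(\ol k)$. By \eqref{eq:all}, every $\mu_i(t)$ is a unit. A surjection of tori is surjective on $\ol\calO$-points, so we may take $t\in\bb T(\ol\calO)$. Lemma \ref{lem:unique} now shows that $u$ is integral. Thus
$$g'\in\bb B(\ol\calO)\,g\,\bigl(\bb H_x(\ol k)\cap\bb G(\ol\calO)\bigr).$$

Let $\ol H$ be the reduced special fibre of the closure of $\bb H_x$ in $\bb G$. By flatness, its geometric points are the reductions of the elements of $\bb H_x(\ol k)\cap\bb G(\ol\calO)$. We have shown that $\bb B_{\bb F_q}\times\ol H$ acts transitively on $\Omega$. As $\Omega$ is irreducible, the identity component is already transitive. By Lang's theorem $\Omega$ has an $\bb F_q$-point. Lifting it to $K$, we find a reduced point in $Kx$.

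The set $Y_x=Kx\cap X^{red}$ is compact and $T_0\backslash\Sigma$ is discrete, so $S(x)$ is finite. By Lemma \ref{lem:unique}, two reduced points with the same image in $T_0\backslash\Sigma$ are conjugate under $U_0T_0$. This proves (1). It also shows $\vol(Y_x)=\sum_{y\in S(x)}\vol(T_0y)$, which gives (3).

The first assertion of (2) is Lemma \ref{lem:inside} with $C=T_0y_j$. For the second, let $uty_j$ be reduced. By \eqref{eq:bdd} and \eqref{eq:all}, the numbers $|\mu_i(t)|\,\|\ell_i(ty_j)\|$ are bounded independently of $u$ and $t$. Since $\Sigma$ is a single $\bb T$-orbit, each $\gamma\in\Delta$ has $\ell_{i,\gamma}(y_j)\ne0$ for some $i$. So \eqref{eq:exp1} bounds $|\gamma(t)|$ from above.\qed

\section{Asymptotics of $K$-invariant functions}

{\bf 2.1.} Let $\mathcal E$ be a smooth representation of $G$. We let $e^\lam\in\bb C[\Lambda]$ act on it by $(\delta_P\delta_L)^{-1/2}(\pi^\lam)\,\pi^\lam$, and write $h\mapsto\hat h$ for the Satake isomorphism $\hec\cong\bb C[\Lambda]^W$. We use the following standard facts (\cite{Cas}, \cite{Lu}).

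For dominant $t=\pi^\lam$ the operator $e_Ite_I$ is invertible on $\mathcal E^I$. Its inverse is supported on elements $g$ with $g^{-1}\in K\pi^\nu K$, where $\nu$ is dominant and $\nu\le\lam$. Together with Jacquet's lemma, this shows that $\mathcal E^I$ maps bijectively onto the $NT_0$-coinvariants of $\mathcal E$. Let $\psi^\natural\in\mathcal E^I$ be the vector with the same image as $\psi\in\mathcal E$. Then
\begin{align}
(t\psi)^\natural&=e_It\psi^\natural=e_{N_0}t\psi^\natural&&(t\text{ dominant}),\label{eq:n1}\\
(t\psi)^\natural&=e_{B_0}t\psi&&(t\text{ deep, depending on }\psi),\label{eq:n2}\\
e_K(\hat h\psi)^\natural&=h*e_K\psi^\natural&&(h\in\hec).\label{eq:n3}
\end{align}
The last identity comes from Bernstein's description of the centre of the Iwahori--Hecke algebra.

Take $\mathcal E=C_c^\infty(X)$ and put $\calD=C_c^\infty(\Sigma)^{T_0}$. Define
$$R\psi(y)=\int_U\psi(uy)\,du,\qquad(\tau_tf)(y)=\delta_P(t)^{1/2}f(t^{-1}y),\qquad\tau_\lam=\tau_{\pi^\lam}.$$
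Then $\tau$ is a unitary action of $\Lambda_X$ on $L^2(\Sigma)^{T_0}$, and $R(t\psi)=\delta_P(t)^{1/2}\tau_tR\psi$. For $f\in\calD$ set
$$\tilde f(uy)=\ch_{U_0}(u)f(y),\qquad\iota f=e_K\tilde f^\natural\in\SKX.$$
A function in $C_c^\infty(X^{op})$ killed by $R$ vanishes in the $U$-coinvariants. Hence
\begin{equation}\label{eq:iR}
\iota R\psi=e_K\psi^\natural\quad\text{for }\psi\in C_c^\infty(X^{op})^{T_0},
\end{equation}
and the right side is $e_K\psi$ if $\psi$ is $I$-invariant. Let $h\in\hec$ act on $\calD$ by substituting $\delta_L^{-1/2}(\pi^\lam)\tau_\lam$ for $e^\lam$ in $\hat h$. By \eqref{eq:n3}, the map $\iota$ is $\hec$-linear.

For a $K$-invariant function $\vphi$ on $X$, define a $T_0$-invariant distribution $\vphi^\infty$ on $\Sigma$ by
$$\int_\Sigma\vphi^\infty f\,dy=\int_X\vphi\cdot\iota f\,dx\qquad(f\in\calD).$$
If $\vphi^\infty$ is a locally integrable function, then \eqref{eq:iR} with $\psi=\ch_{Ix}$ gives
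\begin{equation}\label{eq:avg}
\vphi(x)=\int_I\vphi^\infty(\pr(\kappa x))\,d\kappa\qquad(x\in X^{red}),
\end{equation}
where $I$ has volume $1$.

\medskip\noindent{\bf 2.2.} The next proposition replaces the Cartan decomposition when $\bb X$ is not spherical.

\begin{prop}\label{prop:gen}
Let $\ell\in V^*$ be nonzero and $k$-rational. The $\hec$-module $C_c(K\backslash G)$ is generated by the functions $\ch_{Kg}$ for which $g\ell$ is reduced.
\end{prop}

\begin{proof}
Let $M$ be the submodule they generate, and let $G$ act on $C_c^\infty(G)$ by left translation. Let $O$ be the set of $g\in G$ having a neighbourhood $C$ such that $e_K(b\psi)^\natural\in M$ for all $b\in B$ and $\psi\in C_c^\infty(C)$. It is open and left $B$-stable. By a partition of unity, $\ch_{Kg}\in M$ whenever $Ig\subset O$. So it suffices to prove $O=G$. We use the following criterion.

\smallskip
$(*)$ {\it Suppose that $\ch_{K\pi^\lam g'}\in M$ for all $g'$ in a neighbourhood $C$ of $g$ and all $\lam$ in a translate of a nonempty open subcone of the dominant chamber. Then $g\in O$.}

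\smallskip
Indeed, fix $\psi\in C_c^\infty(C)$. By \eqref{eq:n3}, the $r\in\bb C[\Lambda]$ with $e_K(r\psi)^\natural\in M$ form a $\bb C[\Lambda]^W$-submodule. By \eqref{eq:n2}, it contains $e^\lam$ for all $\lam$ in a translate of the cone. Now $\bb C[\Lambda]$ is generated over $\bb C[\Lambda]^W$ by a finite set of monomials, hence by any translate of that set. So the submodule is all of $\bb C[\Lambda]$, which proves $(*)$.

If $(g\ell)(d)\ne0$, then $\pi^\lam g'\ell$ is reduced for $g'$ near $g$ and $\lam$ deep, so $g\in O$. The Zariski closure $\bb Y$ of $G\setminus O$ is therefore a proper, left $\bb B$-stable subvariety.

Suppose $\bb Y\ne\emptyset$. Its ideal is stable under $\mathrm{Lie}\,B$ but not under $\mathrm{Lie}\,G$. Hence there are a function $f\in k[\bb G]$ vanishing on $\bb Y$, a simple relative root $\alpha$, and a point $g\in G\setminus O$, such that the left derivative of $f$ at $g$ along $\mathfrak g_{-\alpha}$ is nonzero. Choose a compact neighbourhood $C$ of $g$ on which it stays nonzero.

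Identify $\bb N^-$ with its Lie algebra over $\calO$, equivariantly for the maximal split torus. For $g'\in C$ and $t=\pi^\lam$, consider the polynomial $n\mapsto f(t^{-1}ntg')$ on $N^-$. Its terms of weight $\beta$ carry the factor $\pi^{\pair\beta\lam}$, and its terms of weight $\alpha$ form a nonzero linear form on $\mathfrak g_{-\alpha}$. Assume that $\pair\alpha\lam$ is large, and that $\pair{\alpha'-\alpha}\lam$ is large for the other simple relative roots $\alpha'$. Then this linear form dominates all the other nonconstant terms, uniformly in $g'$.

After scaling, the polynomial thus reduces to a nonzero polynomial of degree at most $1$ over $\bb F_q$. So it has no zero on some residue class $N_1^-n_0$, with $n_0\in N_0^-$. As $\bb Y$ is left $\bb B$-stable, we get $In_0tg'\subset O$, and hence $\ch_{Ktg'}\in M$. By $(*)$, $g\in O$, which is a contradiction.
\end{proof}

\begin{cor}\label{cor:obs}
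There are $h_1,\dots,h_s\in\hec$ such that
$$\|\vphi\|_{L^2(X)}\le\sum_j\|h_j*\vphi\|_{L^2(X^{red})}\qquad(\vphi\in\LKX).$$
\end{cor}

\begin{proof}
Write $\check h(g)=h(g^{-1})$. For each $\ell$ there is an identity $\ch_K=\sum_j\check h_j*\ch_{Kg_j}$ in which all $g_j\ell$ are reduced. They stay reduced when $\ell$ moves slightly. By compactness of the projective space of $V^*$ over $k$, finitely many such identities serve for all $\ell$. Integrate the identity for $\ell(x)$ against $g\mapsto\vphi(gx)$. With all the pairs $(h_j,g_j)$ collected in one finite list, we obtain
$$|\vphi(x)|\le\sum_j\bigl(\ch_{X^{red}}\cdot|h_j*\vphi|\bigr)(g_jx).$$
Now take $L^2$-norms and use the invariance of $dx$.
\end{proof}

\noindent{\bf 2.3.} We now express $\vphi^\infty$ through the horospherical transform $R$.

\begin{prop}\label{prop:R}
Let $\vphi\in\SKX$. Then $\vphi^\infty$ is a locally constant function, all $|d_i|$ are bounded on its support, and
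\begin{equation}\label{eq:R}
R\vphi=\int_U\delta_P(t(u))^{1/2}\,\tau_{t(u)}^{-1}\vphi^\infty\,du.
\end{equation}
\end{prop}

\begin{proof}
Let $f\in\calD$ be supported where $|d_i|\ge a$, and let $t=\pi^\lam$ be deep. Then $\tilde f^\natural=(e_Ite_I)^{-1}e_{B_0}t\tilde f$, and $e_{B_0}t\tilde f$ is supported where $\|\ell_i(x)\|\ge aq^{\pair{\mu_i}\lam}$. For dominant $\nu\le\lam$, the elements of $K\pi^\nu K$ have norm at most $q^{\pair{\mu_i}\lam}$ on $V_i^*$. So $\iota f$ is supported where $\|\ell_i(x)\|\ge a$. This proves the assertion on the support of $\vphi^\infty$.

Next let $f\in\calD$ be arbitrary, and put $\psi=\tilde f$. Take $C=s^{-1}N_0s$ with $s\in T$ so deep that $e_C\psi=e_C\psi^\natural$. For $t$ deep relative to $C$, put $\psi_t=t(t^{-1}\psi)^\natural$. By \eqref{eq:n1}, $e_{N_0}\psi_t=\psi^\natural$, so $e_C\psi_t=e_C\psi$. The vector $\psi_t$ is fixed by $tN_1^-t^{-1}$, which is as large as we please. For $n\in C$ we therefore have
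$$e_Kn\psi_t=e_K\,t(n)t\,(t^{-1}\psi)^\natural=e_K(t(n)\psi)^\natural=\delta_P(t(n))^{1/2}\,\iota\tau_{t(n)}f.$$
Write $n=un'$ with $u\in U$ and $n'\in N\cap L$. Then $t(n)$ and $t(u)$ have the same image in $\Lambda_X$, because the $\mu_i$ are characters of $\bb L$. Integration over $C$ gives
$$e_K(\ch_{C\cap U}\otimes f)=\int_{C\cap U}\delta_P(t(u))^{1/2}\,\iota\tau_{t(u)}f\,du.$$

We have $|\mu(t(u))|^{-1}=\|u\ell^-\|$. This tends to infinity with $u$, and exceeds $1$ outside $U_0$ by Lemma \ref{lem:unique}. Pair the last identity with $\vphi$ and enlarge $C$. By the bound on the support we get \eqref{eq:R} as an identity of distributions, with a locally finite sum on the right. The operator in \eqref{eq:R} is $1$ plus terms which strictly lower $|d|$ on supports. Its inverse is a series of the same kind, so $\vphi^\infty$ is locally constant.
\end{proof}

Suppose $|z(\lam)|=q^{\sum_is_i\pair{\mu_i}\lam}$. For large $s_i$ the series \eqref{eq:F} converges, and it is rational in $z$ by Denef's theorem on integrals over semi-algebraic sets \cite{Den}. Since $R$ is $\hec$-linear, its kernel $\omega(\ ;z,y)$ is a Hecke eigenfunction. In this range Proposition \ref{prop:R} says that
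\begin{equation}\label{eq:Mellin}
c(z)^{-1}F\vphi(z;y)=\sum_{\lam\in\Lambda_X}z(\lam)\,(\tau_{-\lam}\vphi^\infty)(y).
\end{equation}

\section{The explicit formula for $\boldsymbol\omega(x;z)$}

In this section $\bb X$ is spherical. Then $T_0\backslash\Sigma$ is discrete, so $\vphi^\infty$ is always a function.

\begin{prop}\label{prop:value}
For every $K$-invariant function $\vphi$ and every $x\in X$,
$$\vphi(x)=\frac1{\sharp S(x)}\sum_{y\in S(x)}\vphi^\infty(y).$$
\end{prop}

\begin{proof}
The set $Y_x=Kx\cap X^{red}$ is nonempty and $I$-stable. By Lemma \ref{lem:unique}, $R\ch_{Y_x}$ is the characteristic function of the union of the classes in $S(x)$. The measure $|d(y)|^{-1/m}dy$ is invariant under the torus which acts simply transitively on $\Sigma$, and $|d|$ is constant on $Y_x$. So these classes have equal volumes. Now apply \eqref{eq:iR} to $\ch_{Y_x}$.
\end{proof}

\noindent{\it Proof of Theorem 2.} The space $\calD$ is a free $\bb C[\Lambda_X]$-module with basis $\ch_{T_0y_j}$, and each entry of $\boldsymbol\omega(\ ;z)^\infty$ is an $\hec$-eigenfunctional on it. For generic $z$, the fibre through $z$ of the finite morphism $Z\to\mathrm{Spec}\,\hec$ is reduced. Hence
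$$\boldsymbol\omega(\ ;z)^\infty=\sum_{z'\sim z}C(z,z')\,\mathbf e(\ ;z')$$
with uniquely determined matrices $C(z,z')$. Put $\Gamma(z,z')=Q\,c(z')^{-1}C(z,z')$. The formula of the theorem then follows from Proposition \ref{prop:value}. A functional equation with matrix $M$ gives $C(z,z')=MC(z',z')$. So it remains to prove that $C(z,z)=Q^{-1}c(z)$.

By Cramer's rule $C(z,z)$ is rational in $z$. We may therefore assume $|z\delta_P^{1/2}|=\prod_i|\mu_i|^{-s_i}$ with large $s_i$. For $u\in U^-$ write $u\in b(u)K$ with $b(u)\in B$. Integration over the big cell gives, for $y\in\Sigma$,
$$\frac{\boldsymbol\omega(ty;z)}{(z\delta_P^{1/2})(t)}=\frac1Q\int_{U^-}\mathbf e(t^{-1}uty;z)\,(z^{-1}\delta_P^{1/2})(b(u))\,du.$$
For dominant $t$, \eqref{eq:exp2} bounds $|d_i(t^{-1}uty)|$ by a constant times $|\mu_i(b(u))|^{-1}$. The integrand is thus dominated by a multiple of $\delta_P(b(u))$, which is integrable. As $t$ becomes deep, the right side tends to $Q^{-1}c(z)\mathbf e(y;z)$, by the Gindikin--Karpelevich formula.

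On the other hand, for deep $t$ the left side equals $\sum_{z'}(z'/z)(t)\,C(z,z')\mathbf e(y;z')$, by Theorem 1(2) and Proposition \ref{prop:value}. Apply a difference operator in $t$ which fixes constants and kills the nontrivial characters $z'/z$. We obtain $C(z,z)\mathbf e(y;z)=Q^{-1}c(z)\mathbf e(y;z)$ for all $y$, as required.\qed

\section{Spherical Fourier transform and Plancherel formula on $\SKX$}

The space $\bb X$ is again arbitrary. Put $\mathcal L=L^2(\Sigma)^{T_0}$, and denote inner products by $(\ ,\ )$. The Fourier transform on $\Lambda_X$ identifies $\mathcal L$ with $L^2(Z^1)\otimes L^2(\mathcal F)^{T_0}$. There $\tau_\lam$ acts by $z(\lam)$, and $h\in\hec$ acts by $\hat h(z\delta_L^{-1/2})$. This is a $*$-representation of $\hec$, since the longest Weyl element of $L$ fixes $z$ and inverts $\delta_L$.

\begin{lem}\label{lem:iso}
Let $f,f'\in\calD$, and let $\xi,\xi'\in\Lambda$ lie in the interior of $\calV$. For large $n$,
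$$Q\,(\iota\tau_{n\xi}f,\ \iota\tau_{n\xi'}f')=(\tau_{n\xi}f,\ \tau_{n\xi'}f').$$
\end{lem}

\begin{proof}
We may take $f=\ch_C$ and $f'=\ch_{C'}$. Let $Y=U_0tC$ and $Y'=U_0t'C'$ be the sets of Lemma \ref{lem:inside}, with $t=\pi^{n\xi}$ and $t'=\pi^{n\xi'}$. They are $I$-stable, so \eqref{eq:iR} gives $\iota\ch_{tC}=e_K\ch_Y$, and likewise for $Y'$. Hence
$$Q\,(\iota\ch_{tC},\iota\ch_{t'C'})=\vol(KY\cap Y')=\vol(Y\cap Y')=\vol(tC\cap t'C').\qedhere$$
\end{proof}

\begin{lem}\label{lem:bdd}
The map $\iota$ extends to a bounded operator $\mathcal L\to\LKX$. In particular $\vphi^\infty=\iota^*\vphi\in\mathcal L$ for $\vphi\in\LKX$.
\end{lem}

\begin{proof}
Decompose $\LKX$ as a direct integral over the joint spectrum of $\hec$. Fix $f\in\calD$ and a strictly dominant $\xi\in\Lambda$. For almost every point $s$ of the spectrum, the map $r\mapsto(\iota\,r(\tau)f)(s)$ on $\bb C[\Lambda_X]$ factors through the fibre over $s$. So
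$$(\iota\tau_{n\xi}f)(s)=\sum_j\zeta_j^np_j(n),$$
where the $p_j$ are vector-valued polynomials, and the $\zeta_j$ are the distinct values of $z(\xi)$ for $z\in Z$ above $s$. There are at most $\sharp W$ of them, and $|\zeta_j|=1$ by Proposition \ref{prop:bound}.

The mean of the squared norm over $1\le n\le N$ tends to infinity unless all $p_j$ are constant. In that case it tends to $\sum_j\|p_j\|^2\ge\|(\iota f)(s)\|^2/\sharp W$. Fatou's lemma and Lemma \ref{lem:iso} give $\|\iota f\|^2\le\sharp W\,Q^{-1}\|f\|^2$. The last assertion follows because $\iota$ commutes with complex conjugation.
\end{proof}

For $f\in\mathcal L$ put $Af=e_I\bigl((f\circ\pr)|_{X^{red}}\bigr)$. By Lemma \ref{lem:unique}, each $U$-orbit meets $X^{red}$ in at most one $U_0$-orbit. So $A:\mathcal L\to L^2(X^{red})$ has norm at most $1$. By \eqref{eq:avg}, $A\vphi^\infty$ is the restriction of $\vphi$ to $X^{red}$.

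\begin{lem}\label{lem:outside}
If $\xi\in\Lambda$ lies outside $\calV$, then $\|A\tau_{n\xi}f\|\to0$ as $n\to\infty$, for every $f\in\mathcal L$.
\end{lem}

\begin{proof}
Choose $\gamma\in\Delta$ with $\pair\gamma\xi<0$, and $i$ with $\ell_{i,\gamma}\not\equiv0$. By density we may take $f=\ch_C$, where $C$ is compact, open and $T_0$-stable, and $\ell_{i,\gamma}$ has no zero on $C$. Put $t=\pi^{n\xi}$ and $Y=X^{red}\cap\pr^{-1}(tC)$. Then
$$\|A\ch_{tC}\|^2=(e_I\ch_Y,\ch_Y)\le\vol(tC)\cdot\sup_{x\in Y}\vol\{\kappa\in I\mid\kappa x\in Y\}.$$
It suffices to show that the supremum tends to $0$.

For $x\in Y$, \eqref{eq:bdd} and \eqref{eq:exp1} give $\|\ell_i(x)\|\gg|\gamma(t)|\,|\mu_i(t)|^{-1}$. If $\kappa x\in Y$, then $|d_i(\kappa x)|\ll|\mu_i(t)|^{-1}$. So $\ell=\ell_i(x)$ satisfies
$$|(\kappa\ell)(d_i)|\le\varepsilon_n\|\ell\|,$$
where $\varepsilon_n\to0$ does not depend on $x$. For fixed $\ell\ne0$ the function $\kappa\mapsto(\kappa\ell)(d_i)$ is a nonzero polynomial, so the volume of the set of such $\kappa$ decreases to $0$. This volume is locally constant in $\ell$, which ranges over a compact projective space over a finite extension of $k$. By Dini's theorem the convergence is uniform.
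\end{proof}

\begin{thm}\label{thm:norm}
For every $\vphi\in\LKX$ one has $\displaystyle\|\vphi\|^2=\frac Q{\sharp W_X}\|\vphi^\infty\|^2$.
\end{thm}

\begin{proof}
Choose a Borel section $s\mapsto\chi_s$ of $\mathrm{Hom}(\Lambda,\bb C^\times)\to\mathrm{Spec}\,\hec$. Partition $Z^1$ into Borel sets $Z_w$, $w\in W$, such that $z\delta_L^{-1/2}=w\chi_s$ whenever $z\in Z_w$ lies above $s$. Let $E_w$ be the corresponding projections in $\mathcal L$.

Take $\xi\in\Lambda$ with $\pair\gamma{w\xi}\ne0$ for all $\gamma\in\Delta$ and $w\in W$. The function $s\mapsto\chi_s(\xi)/|\chi_s(\xi)|$ defines unitary operators on $\LKX$ and on $\mathcal L$, both denoted by $J$. The bounded intertwining operators $\iota$ and $\iota^*$ commute with $J$. On $\mathcal L$ we have
$$J^n=\sum_w\tau_{nw\xi}E_w.$$
Put $E=\sum_{w\xi\in\calV}E_w$. We claim that $Q^{1/2}\iota$ maps $E\mathcal L$ isometrically onto $\LKX$.

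By Lemma \ref{lem:bdd} and density, the two sides of Lemma \ref{lem:iso} differ by $o(1)$ for arbitrary $f,f'\in\mathcal L$. So for $f\in E\mathcal L$,
$$Q\|\iota f\|^2=Q\|\iota J^nf\|^2=\|J^nf\|^2+o(1)=\|f\|^2+o(1).$$
Thus the map is isometric. Let $\vphi$ be orthogonal to its image, so that $E\vphi^\infty=0$. Then $E(h_j*\vphi)^\infty=0$ for the $h_j$ of Corollary \ref{cor:obs}. That corollary and Lemma \ref{lem:outside} give
$$\|\vphi\|=\|J^n\vphi\|\le\sum_j\sum_{w\xi\notin\calV}\|A\tau_{nw\xi}E_w(h_j*\vphi)^\infty\|\longrightarrow0.$$
This proves the claim. Consequently, for every $\vphi$,
$$\|\vphi\|^2=Q\sum_{w\xi\in\calV}\|E_w\vphi^\infty\|^2.$$

The right side depends only on the chamber of $\xi$ in a rational hyperplane arrangement, so the identity holds for almost all $\xi\in\Lambda\otimes\bb R$. Average it over the unit sphere. By Proposition \ref{prop:angle}, each $w$ is counted with weight $1/\sharp W_X$.
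\end{proof}

\noindent{\it Proof of Theorem 3.} Let $\vphi\in\SKX$. For almost every $y\in\mathcal F$, the coefficients of the series \eqref{eq:Mellin} are square summable, by Lemma \ref{lem:bdd}. They vanish unless all $\pair{\mu_i}\lam$ are bounded above, by Proposition \ref{prop:R}. So the series converges whenever all $s_i>0$, and \eqref{eq:Mellin} holds there by analytic continuation.

As all $s_i\to0$, the series tends in $L^2(Z^1)$ to the Fourier transform of $\vphi^\infty$. The rational function on the left tends almost everywhere to its restriction to $Z^1$. Parseval's identity therefore gives
$$\|\vphi^\infty\|^2=\int_{\mathcal F}\int_{Z^1}|F\vphi(z;y)|^2\,|c(z)|^{-2}\,dz\,dy.$$
Now (1) follows from Theorem \ref{thm:norm} by polarization, and (2) is the case $\psi=\ch_{Kx}$.

By Theorem \ref{thm:norm}, $\LKX$ embeds in $\mathcal L$. By its proof, each $E_w\mathcal L$ embeds in $\LKX$. This gives the first assertion of (3). If $\bb P\ne\bb G$, then $\rho_P\ne0$, so $Z^1$ has positive dimension and the spectral measure has no atoms.\qed

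\appendix
\section{The relative invariant $d$}

We prove Lemma \ref{lem:d}. Apply the local structure theorem to any relative invariant whose line has stabilizer exactly $\bb P$. It shows that the generic stabilizer of $\bb P$ on $\bb X$ is conjugate to a group $\bb L'$ with $[\bb L,\bb L]\subset\bb L'\subset\bb L$. In particular it is reductive.

Suppose first that $\bb X$ is spherical. Choose a subspace $\mathfrak c$ of the centre of $\mathfrak l$, defined over $k$ and complementary to $\mathfrak l'$ in $\mathfrak l$. Let $\eta_1,\dots,\eta_n$ be a basis of the ideal $\mathfrak c\oplus\mathfrak u$ of $\mathfrak p$. Then
$$d(x)=\varpi\bigl((\eta_1x\wedge\dots\wedge\eta_nx)^{\otimes2}\bigr)$$
has weight $4\rho_P$, and it is nonzero exactly on the open $\bb B$-orbit.

In general, relative invariants of weight $2m\rho_P$ correspond to nonzero $\bb H$-invariant sections of the $m$-th anticanonical power on $\bb Y=\bb G/\bb P$. The space of invariant sections is defined over $k$, so we may work over $\ol k$. By taking products of translates we may assume that $\bb H$ is connected. We must show that $\bb Y$ has a semistable point.

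Suppose not. Then one Hesselink stratum is open \cite[\S\S12--13]{Ki}. It has the form $\bb H\times^{\bb Q}\bb Y_\zeta$, where $\bb Q\subset\bb H$ is the parabolic subgroup of a cocharacter $\zeta$, and $\bb Y_\zeta$ is the set of points attracted by $\zeta$ to an open subset of its fixed locus. Take a generic $y\in\bb Y_\zeta$, with limit $y_0$. Instability means that the sum of the weights of $\zeta$ on $T_{y_0}\bb Y$ is negative. Let $a_i$ be the positive weights. The negative weights are those of $\mathfrak h/\mathfrak q$, namely the $-b_j$, where the $b_j$ are the weights of the unipotent radical $\bb R$ of $\bb Q$.

The stabilizer of $y$ is reductive and lies in $\bb Q$, so it meets $\bb R$ trivially. The points attracted to $y_0$ form an $\bb R$-stable affine space, with coordinates $x_i$ of weights $a_i$. Take a basis $\eta_j$ of $\mathrm{Lie}\,\bb R$ with weights $b_j$. Some maximal minor of the matrix $(\eta_jx_i)$ is nonzero at $y$. It is a polynomial of weighted degree $\sum_{i\in S}a_i-\sum_jb_j$, for some set $S$ of indices. Hence $\sum_ia_i\ge\sum_jb_j$, a contradiction.\qed

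\section{A bound for the Satake parameters}

For $\chi\in\mathrm{Hom}(\Lambda,\bb C^\times)$ define $\mathrm{Re}\,\chi$ by $|\chi(\lam)|=q^{\pair{\mathrm{Re}\,\chi}\lam}$.

\begin{prop}\label{prop:bound}
If $\chi$ lies in the joint spectrum of $\hec$ on $\LKX$, then $\|\mathrm{Re}\,\chi\|\le\|\rho_L\|$. If moreover $\chi=z\delta_L^{-1/2}$ with $z\in Z$, then $z$ is unitary.
\end{prop}

The case $\rho_L=0$ is a temperedness statement. For real and complex groups, criteria of this kind are due to Benoist and Kobayashi \cite{BeK}. Put $\rho=\rho_P+\rho_L$, let $\rho_L^+$ be the dominant conjugate of $\rho_L$, and set $\rho'=\rho-\rho_L^+$.

\begin{lem}\label{lem:lct}
Let $\ell\in V^*$ be nonzero and $k$-rational, let $\xi\in\Lambda$ be dominant, and let $b\ge0$ be an integer. Put $\theta=\pair{\rho'}\xi-b/2m$. For every $\varepsilon>0$,
$$\vol\{\kappa\in K\mid\|\pi^{n\xi}\kappa\ell\|\le q^{nb}\}=O(q^{-n(\theta-\varepsilon)}).$$
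\end{lem}

\begin{proof}
We may assume $\theta>0$, and then $\pair\mu\xi>b$. Write $v=\sum_jv_j$ for $v\in V^*$, where $\xi(a)v_j=a^{-j}v_j$. Let $\mathfrak a_j\subset k[\bb G]$ be the ideal generated by the coordinates of the maps $g\mapsto(g\ell)_{j'}$ with $j'\ge j$. Let $M$ be a common multiple of the positive numbers $j-b$ which occur, and put
$$\mathfrak b_\ell=\sum_{j>b}\mathfrak a_j^{M/(j-b)}.$$
These nonzero ideals are left $\bb B$-stable. They descend to the projective variety $\bb B\backslash\bb G$, and form an algebraic family parametrized by the projective space of $V^*$. Their log canonical threshold is lower semicontinuous \cite{DK} and $\bb G$-invariant. It is therefore smallest on the closed orbit, that is, at $\ell^-$.

We estimate the threshold at $\ell^-$ over $\bb C$. Take a maximal compact subgroup $K_{\bb C}$ of $\bb G(\bb C)$ and an invariant hermitian norm on $V^*$. Since $\mu=2m\rho_P$, the function $g\mapsto\int_{K_{\bb C}}\|g\kappa\ell^-\|^{-1/m}d\kappa$ is the elementary spherical function with real parameter $2\rho_L$. Harish-Chandra's estimate \cite[\S4.6]{GV} bounds its value at $\xi(r)$, $0<r<1$, by $O(r^{2\pair{\rho'}\xi-\varepsilon})$.

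Let $|\mathfrak b|$ denote the maximum of the absolute values of generators of an ideal $\mathfrak b$. If $|\mathfrak b_{\ell^-}|(\kappa)\le r^M$, then $\|\xi(r)\kappa\ell^-\|\ll r^{-b}$. By Chebyshev's inequality, such $\kappa$ form a set of volume $O(r^{2\theta-\varepsilon})$. So $|\mathfrak b_{\ell^-}|^{-2a}$ is integrable for $a<\theta/M$, and all the thresholds are at least $\theta/M$.

A log resolution over $k$ now shows that $|\mathfrak b_\ell|^{-a}$ is integrable on $K$ for $a<\theta/M$. On the set in the statement we have $|\mathfrak b_\ell|\ll q^{-nM}$. The lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $\omega_\chi$ be the zonal spherical function on $G$ with parameter $\chi$, and let $\omega_0$ be the one with parameter $\delta_L^{1/2}$. Then $\omega_0(g^{-1})=\omega_0(g)$, and for dominant $\nu$ one has the standard estimates \cite{Mac}
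\begin{equation}\label{eq:zonal}
q^{-\pair{\rho'}\nu}\ll\omega_0(\pi^\nu)\ll(1+\|\nu\|)^{O(1)}q^{-\pair{\rho'}\nu}.
\end{equation}

Let $\vphi=\ch_{Kx}$. The coefficient $(\pi^\nu\vphi,\vphi)$ is at most $\vol(Kx)$ times the volume of the set of $\kappa\in K$ with $\|\pi^\nu\kappa\ell(x)\|\le\|\ell(x)\|$. Fix a large number $D$, and put $n=\lceil\|\nu\|/D\rceil$. Choose a dominant $\xi\in\Lambda$ at bounded distance from $\nu/n$. Only finitely many $\xi$ occur. For large $n$, the above $\kappa$ satisfy $\|\pi^{n\xi}\kappa\ell(x)\|\le q^{nb}$, with $b$ independent of $D$. Lemma \ref{lem:lct} gives $(\pi^\nu\vphi,\vphi)\ll_Dq^{-\pair{\rho'}\nu+b'n}$, with $b'$ independent of $D$. Hence, for every $\varepsilon>0$,
$$0\le(\pi^\nu\vphi,\vphi)\ll_\varepsilon q^{\varepsilon\|\nu\|}\,\omega_0(\pi^\nu).$$

We now argue as in \cite{CHH}. Let $h\in\hec$ be nonnegative. The support of $(h^**h)^{*n}$ has radius $O(n)$, so
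$$\limsup_n\,\bigl((h^**h)^{*n}*\vphi,\vphi\bigr)^{1/2n}\le\int_Gh\,\omega_0\,dg.$$
The functions $\vphi$ span a dense subspace. By the spectral theorem, the right side bounds the operator norm of $h$. Thus $|\omega_\chi|\le\omega_0$ for $\chi$ in the spectrum.

For dominant $\xi$, let $h_n\in\hec$ have Satake transform $\sum_we^{nw\xi}$. It is supported on the sets $K\pi^\nu K$ with $\nu\le n\xi$. Macdonald's Plancherel measure is a probability measure on the unitary parameters, so $\|h_n\|_{L^2(G)}\le\sharp W$. We have $\vol(K\pi^\nu K)\ll q^{2\pair\rho\nu}$. The Cauchy--Schwarz inequality and \eqref{eq:zonal} therefore give
$$\Bigl|\sum_w\chi(w\xi)^n\Bigr|=|\hat h_n(\chi)|\ll n^{O(1)}q^{n\pair{\rho_L^+}\xi}.$$
It follows that $\pair{\mathrm{Re}\,\chi}{w\xi}\le\|\rho_L\|\,\|\xi\|$ for all $w$ and all dominant $\xi$, which is the first assertion. For the second, $\mathrm{Re}\,z$ is fixed by the Weyl group of $L$ and hence is orthogonal to $\rho_L$. So $\|\mathrm{Re}\,\chi\|^2=\|\mathrm{Re}\,z\|^2+\|\rho_L\|^2$, and $\mathrm{Re}\,z=0$.
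\end{proof}

\section{Relation with spaces of matrices}

Let $X$ be the space of unitary hermitian matrices of size $2n$, and let $q$ be odd. Then $\bb P=\bb B$ and $W_X=W$, and the representatives $x_\lam$ of \cite{HK} are reduced. The variable $z\in\bb C^n$ of \cite{HK} corresponds to our character $\lam\mapsto q^{-2\pair\lam z}$, and our $c$ is the function $\gamma$ of \cite[\S3]{HK}. With $w_n(t)=\prod_{i=1}^n(1-t^i)$, one has
$$Q=\frac{w_{2n}(-q^{-1})}{(1-q^{-2})^n},\qquad p(1_{2n})=\frac{(1-q^{-1})^nw_n(-q^{-1})^2}{w_{2n}(-q^{-1})}.$$
Normalize the spherical function and the orbit volume to be $1$ at $1_{2n}$. By Theorem 1(3), the constant in Theorem 3 then becomes
$$\frac{Q\,p(1_{2n})}{\sharp W}=\frac1{2^nn!}\cdot\frac{w_n(-q^{-1})^2}{(1+q^{-1})^n},$$
which is the constant of \cite[Theorem 4]{HK}.

Next let $X$ be the space of nondegenerate symmetric matrices of size $n$, with $G=GL_n(k)$ and $p$ arbitrary. Let $m_i(x)$ be the lower right minor of size $i$. A matrix is reduced exactly when every $|m_i(x)|$ is maximal in its $K$-orbit. Its class in $T_0\backslash\Sigma$ is the sequence $(m_i/m_{i-1})_i$ in $(k^\times/\calO^{\times2})^n$. Over dyadic fields these sequences play the role of Beli's good bases of norm generators \cite{Be}. Theorem 2 expresses the spherical function of any quadratic lattice, diagonalizable or not, as an average over its reduced sequences.

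\end{document}
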